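\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\hG}{\widehat G}
\newcommand{\hGa}{\widehat\Gamma}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\diag}{diag}

\title[The congruence subgroup conjecture in type A]{Serre's congruence subgroup conjecture for special linear and unitary groups}
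\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Serre's congruence subgroup conjecture for the groups of type $A$ over number fields, apart from the norm-one and unitary groups of division algebras of odd degree and one configuration of rank two. In particular, it holds for all lattices in $SL_n(\R)$ and $SL_n(\C)$ with $n\geq4$ even. We give applications to characters and to measure-preserving actions.
\end{abstract}

\tableofcontents

\section{Introduction}

A character of a discrete group is a normalized positive definite class function. Ever since the work of Thoma, it has been a basic problem to list the extremal characters of a given group. For an arithmetic group of higher rank, Connes suggested that each of them is either supported on the center or comes from a finite-dimensional representation. Bekka \cite{bekka} proved this for $SL_n(\mathbb Z)$, and Peterson and Thom \cite{PT} for $SL_2$ over rings of $S$-integers with infinitely many units. It was later established for irreducible lattices in groups with a Kazhdan factor \cite{BBH} and for non-uniform lattices \cite{DGGHL}. The corresponding statement about stabilizers of measure-preserving actions was recently proved in \cite{MY}.

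Such a theorem yields a list of characters only if the finite quotients of the group are known. For the groups of Peterson and Thom they had been determined by Serre \cite{serre}. For their cocompact relatives, finding them is the main open part of the congruence subgroup problem, which we now recall.

\begin{defn}
Let $G$ be an absolutely almost simple, simply connected group over a number field $k$.
\begin{itemize}
\item A finite set $S$ of places is \emph{admissible} if it contains the archimedean places, $G$ is isotropic at every finite place in $S$, and $\sum_{v\in S}\rk_{k_v}G\geq2$.
\item The \emph{congruence kernel} is the kernel of the map from the profinite completion of an $S$-arithmetic subgroup of $G(k)$ to its congruence completion.
\end{itemize}
\end{defn}

Serre conjectured that the congruence kernel is finite whenever $S$ is admissible. After Bass, Milnor and Serre \cite{BMS,serre}, Raghunathan settled the case where $G$ is isotropic over $k$. Kneser, Rapinchuk and Tomanov treated the anisotropic groups of types $B_n$, $C_n$ ($n\geq 2$), $D_n$ (without triality), $E_7$, $E_8$, $F_4$, $G_2$, and the unitary groups of hermitian forms in at least four variables over a field. See the survey \cite{PRsurvey}. These proofs rely on unipotent elements or on a good supply of semisimple subgroups. For the anisotropic groups of type $A$ built from noncommutative division algebras, the results in the literature concern infinite sets $S$; see \cite{PR16} and \cite{rap26}, where the conjecture for finite $S$ is recorded as open.

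Our main result, Theorem \ref{main}, is that \emph{Serre's conjecture holds for every group $G$ of type $A$ over a number field and every admissible $S$, except possibly in the following two situations:}
\begin{enumerate}
\item[(a)] \emph{$G$ is $SL_1(D)$ or $SU_1(D,\tau)$ for a division algebra $D$ of odd degree;}
\item[(b)] \emph{$G(k_v)$ is non-compact for only one $v\in S$, and this group is $SL_3(\Delta)$ for a central division algebra $\Delta$ over $k_v$, possibly $k_v$ itself.}
\end{enumerate}
Thus all inner and outer forms of $SL_n$ with $n$ even are covered, over any number field, as soon as the $S$-rank is at least three. If $n$ is even and prime to $3$, there is no exception at all. We do not settle (a) and (b), nor the types $E_6$ and triality $D_4$. For anisotropic outer forms the proof uses the Margulis--Platonov conjecture, established in the recent preprint \cite{OAI}. For inner forms this input has long been known.

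The proof has two parts. For a quaternion algebra, we show that if the conjecture fails, then a random element of the profinite completion has a very small centralizer. A $2$-descent shows, on the other hand, that most elements of the arithmetic group commute with a unit which is non-trivial modulo one of finitely many given primes. In higher degree we choose an involution $\theta$ of $G$. For suitable $t$, the element $t\theta(t)^{-1}$ lies in a quaternionic subgroup, over a number field which varies with $t$. The quaternion case, applied over all these fields, forces $\theta$ to act almost trivially on the congruence kernel.

Several ingredients go back to earlier work. The use of centralizers of rational elements to prove centrality, and the passage to quotients of the congruence kernel which are products of simple groups, are due to Rapinchuk, Platonov and Prasad \cite{PlR92,PR16}. Our estimate for Selmer groups is a first moment argument in the tradition of \cite{HB,FK}; see \cite{KPS} for upper bounds in thin families. One step follows Erd\H{o}s's work on the multiplication table \cite{erdos}, and lattice points are counted by mixing as in \cite{EM}.

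Section \ref{csp} contains the proof of the main theorem. Section \ref{appl} draws the consequences for characters and for actions on probability spaces.

\section{The congruence subgroup property}\label{csp}

\subsection{Generalities}

Let $G$ be of type $A$ and let $S$ be admissible. For a finite place $v$ we write $O_v$, $\varpi_v$ and $q_v$ for the valuation ring, a uniformizer and the size of the residue field. Absolute values are normalized. We put $G_S=\prod_{v\in S}G(k_v)$ and denote by $\A$ the ring of adeles away from $S$. Fix a compact open subgroup $K=\prod_{v\notin S}K_v$ of $G(\A)$, with $K_v=G(k_v)$ whenever this group is compact, and set $\Gamma=G(k)\cap K$.

The subgroups of finite index in $\Gamma$ define a topology on $G(k)$. By strong approximation, the completion $\hG$ fits into an exact sequence
$$1\to C\to\hG\xrightarrow{\ \pi\ }G(\A)\to1 .$$
Here $\hGa=\pi^{-1}(K)$ is the profinite completion of $\Gamma$, and $C$ is the congruence kernel. We need the following known results.

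\begin{thm}\label{known}
\begin{enumerate}
\item If $C$ is central in $\hG$, then it is dual to the metaplectic kernel of $(G,S)$. Its order then divides the number of roots of unity in $k$. It is trivial if, in addition, $S$ contains a finite place, or a real place $v$ with $G(k_v)$ not simply connected.
\item Let $T$ be a finite set of places outside $S$ which contains all finite places where $G$ is anisotropic. Then every subgroup of finite index in $G(k)\cap\prod_{v\in T}K_v$ is open in the topology induced from $\prod_{v\in T}K_v$.
\end{enumerate}
\end{thm}

For (1) see \cite{PR96} and \cite[Theorems 2 and 3]{PRsurvey}. Part (2) is the triviality of the congruence kernel for a cofinite set of places, a special case of the results of \cite{PR16}. Both are proved there under the Margulis--Platonov conjecture: every non-central normal subgroup of $G(k)$ is the preimage of an open normal subgroup of the product of the compact groups $G(k_v)$, $v$ finite. This holds for inner forms and isotropic groups \cite[3.5]{PRsurvey}, and in general by \cite{OAI}.

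We also use that $\Gamma$ is finitely generated and that its non-central normal subgroups have finite index \cite{margulis}. If $G$ is isotropic at a finite place $v$, then $G(k_v)$ is perfect and all its proper open subgroups are compact \cite{prasad}.

\begin{lem}\label{mixing}
Let $\Lambda\subset\Gamma$ have finite index, let $\gamma\in G(k)$, and let $\mathcal O$ be a compact neighborhood of $1$ in $G_S$. As $h\to\infty$ in $G_S$,
$$\sum_{t\in\gamma\Lambda}\vol(t\mathcal O\cap\mathcal Oh)\longrightarrow\frac{\vol(\mathcal O)^2}{\vol(\Lambda\backslash G_S)} .$$
\end{lem}
\begin{proof}
The sum is a matrix coefficient of $L^2(\Lambda\backslash G_S)$. Since $S$ is admissible, $G_S$ has no proper closed subgroup of finite index. By strong approximation, $\Lambda G(k_v)$ is therefore dense in $G_S$ for each non-compact factor $G(k_v)$. Now apply the Howe--Moore theorem.
\end{proof}

The group $G(\A)$ acts by conjugation on the conjugacy classes of $C$ and on the open normal subgroups of $C$. The latter have open stabilizers.

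\begin{lem}\label{reduction}
Suppose that every open subgroup of $C$ which is normal in $\hGa$ is fixed by $G(k_w)$ for all but finitely many $w$. Then $C$ is central.
\end{lem}
\begin{proof}
Let $N$ be such a subgroup and let $N_\infty$ be the intersection of its $\hG$-conjugates. It suffices to show that $\bar C=C/N_\infty$ is central in $\bar G=\hG/N_\infty$. Choose $T$ as in Theorem \ref{known}(2), containing all places $w$ for which $G(k_w)$ moves $N$. Write $G(\A)=G_T\times G^T$, and let $Y,Z\subset\bar G$ be the preimages of the two factors.

The group $G^T$ fixes all conjugates of $N$ and has no non-trivial continuous finite quotient. So $Z$ acts by inner automorphisms on $C/N'$ for every finite intersection $N'$ of such conjugates. By compactness $Z=Z_1\bar C$, where $Z_1$ is the centralizer of $\bar C$ in $Z$. Let $Z'$ be the closure of $[Z_1,Z_1]$. It is normal in $\bar G$ and maps onto $G^T$.

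For $y\in Y$, the map $z\mapsto[y,z]$ is a homomorphism from $Z_1$ to the center of $\bar C$. Hence $Z'$ commutes with $Y$. As $\bar G=YZ'$, the group $Z'\cap\bar C$ is central in $\bar G$. Finally, $\bar G/Z'$ is an extension of $G_T$ by $\bar C/(Z'\cap\bar C)$. The preimage of $\prod_{v\in T}K_v$ in this extension is profinite, and $G(k)\cap\prod_{v\in T}K_v$ is dense in it. Theorem \ref{known}(2) gives $\bar C\subset Z'$.
\end{proof}

\subsection{The main proposition}

In this subsection $G=SL_1(D)$ for a quaternion algebra $D$, and the $K_v$ are the norm-one groups of the completions of a maximal order $\mathcal M$. We write $K(\fn)$ and $K_v(\fn)$ for the principal congruence subgroups. Congruences for an element of $\hGa$ refer to its image in $K$.

\begin{prop}\label{generic}
Suppose that $C$ is not central. Then there are $\kappa>0$, a non-zero ideal $\fn$, and an infinite set $\mathcal P$ of places $w\nmid\fn$ splitting $D$, with the following property. For every finite $W\subset\mathcal P$ there is an open and closed set $\mathcal E\subset\hGa$ such that
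\begin{enumerate}
\item $\mathcal E$ occupies a proportion at least $\kappa$ of each fibre of $\pi$ over $K(\fn\prod_{w\in W}w^2)$;
\item if $b\in\hGa$ commutes with an element of $\mathcal E$, then $b\equiv\pm1$ modulo $w$ for every $w\in W$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{reduction}, some open subgroup $N\subset C$, normal in $\hGa$, is moved by $G(k_w)$ for infinitely many $w$. Choose $N$ of least index, and let $M/N\subset C/N$ be a minimal normal subgroup of $\hGa/N$. Then $M/N$ is a power of a finite simple group $F$, and $G(k_w)$ fixes $M$ for almost all $w$.

Choose an open normal subgroup $\Delta\subset\hGa$ with $\Delta\cap C=N$ and $\pi(\Delta)=K(\fn_0)$ for some $\fn_0$. Put $H=\Delta M$. Then $\pi$ identifies $H/M$ with $K(\fn_0)$, compatibly with conjugation by $\hGa$. Let $\mathcal V$ be the variety of groups generated by $C/N$. It is locally finite, and $K(\fn_0)$ is topologically finitely generated. So there is $\fn\subset\fn_0$ such that $K(\fn)$ dies in every finite continuous quotient of $K(\fn_0)$ belonging to $\mathcal V$.

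Consider a place $w\nmid\fn$ which splits $D$, has $q=q_w\geq7$ prime to $|C/N|$, and is such that $G(k_w)$ fixes $M$ and moves $N$. Let $g\in\hG$ lift $\diag(\varpi_w,\varpi_w^{-1})\in G(k_w)$, and set
$$H_w=H\cap\pi^{-1}(K(\fn_0w^2)),\qquad \Delta_w=H_w\cap\bigcap_{y\in\hGa g}y\Delta y^{-1}.$$
These are open normal subgroups of $\hGa$. For $y\in\hGa g$ we have $y^{-1}H_wy\subset\Delta C$, so conjugation by $y^{-1}$ gives a homomorphism $H_w\to\Delta C/\Delta=C/N$. It maps $M$ onto $M/N$. Therefore $H_w/\Delta_w\in\mathcal V$, and $P_w=M\Delta_w/\Delta_w$ is a subdirect product of copies of $F$, hence a power of $F$.

The group $H_w/M\Delta_w$ is a quotient of $K(\fn_0w^2)$ of order prime to $q$. It is thus a quotient of the factor of $K(\fn_0)$ away from $w$. By the choice of $\fn$,
\begin{equation}\label{level}
M\Delta_w\supset H\cap\pi^{-1}(K(\fn w^2)),\qquad\text{so}\qquad[\hGa:M\Delta_w]\leq cq^6
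\end{equation}
with $c$ independent of $w$.

If $F$ is abelian, let $V$ be the vector space $P_w$. Otherwise let $V$ be the rational vector space on the set of simple factors of $P_w$. In both cases $\hGa/M\Delta_w$ acts on $V$. Put $\vartheta=1-1/|F|$. The proportion of elements of $P_w$ which commute with some member of a given coset $bM\Delta_w$ is at most $\vartheta^{\rk(b-1)}$, the rank being taken on $V$. This is clear in the abelian case. In the other case the support of such an element is $b$-invariant. A cycle of $b$ of length $j$ lies inside or outside the support of a random element with probability at most $\vartheta^{j-1}$, independently for different cycles.

We claim that $\rk(b-1)\geq(q-1)/8$ if $b\not\equiv\pm1$ modulo $w$. The group $K_w\subset H/M$ acts non-trivially on $V$. Otherwise it would fix $gNg^{-1}$, which is also fixed by $gK_wg^{-1}$, and these two groups generate $G(k_w)$. Hence the upper unipotent subgroup $U\cong O_w$ of $K_w$ acts non-trivially. After extending scalars, $V$ is a sum of eigenspaces for $U$. The non-trivial characters which occur are permuted by the squares of units, so there are at least $(q-1)/2$ of them. If $\lambda$ is a unit with $\lambda^4\not\equiv1$ modulo $w$, then $\delta=\diag(\lambda^2,\lambda^{-2})$ fixes none of these characters. Thus $\rk(\delta-1)\geq(q-1)/4$.

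After a conjugation, the lower left entry $\gamma$ of the $w$-component of $b$ is a unit. For $u=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\in K_w$, the commutator $[b,u]$ lies in $K_w\subset H/M$ and has trace $2+s^2\gamma^2$. With $s=(\lambda-\lambda^{-1})/\gamma$ it is conjugate to $\delta$ in $K_w$. Since $\rk([b,u]-1)\leq2\rk(b-1)$, the claim follows.

Let $B_w\subset P_w$ be the set of elements which commute with the image of some $b\not\equiv\pm1$ modulo $w$. It has density at most $cq^6\vartheta^{(q-1)/8}$. Choose an infinite set $\mathcal P$ of places as above for which these bounds add up to at most $1/2$. Given $W$, let $\mathcal E$ consist of the $t\in H$ over $K(\fn\prod_Ww^2)$ with $t\Delta_w\notin B_w$ for all $w\in W$. Each fibre in question meets $H$ in a coset of $M$, which by \eqref{level} maps uniformly onto $P_w$. So we may take $\kappa=1/(2[C:M])$.
\end{proof}

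\subsection{Some sieve estimates}

The first lemma is a form of Selberg's sieve.

\begin{lem}\label{sieve}
Let $(g_v)$ be finitely many random variables with values in $[0,1]$ and means $m_v>0$, indexed by primes of $k$, and let $Q>1$. Suppose that the $g_v$ with $v\mid\fq$ are independent whenever $\Nm\fq\leq Q^2$, and that $\sum_v(1-m_v)\log q_v\leq\frac12\log Q$. Then $\EE\prod g_v\leq2\prod m_v$.
\end{lem}
\begin{proof}
By tossing independent coins with biases $g_v$, we may assume $g_v\in\{0,1\}$. Summing over squarefree $\fq$ of norm at most $Q$, put
$$Z=\sum_\fq\prod_{v\mid\fq}(g_v/m_v-1),\qquad J=\sum_\fq\prod_{v\mid\fq}(1/m_v-1).$$
Then $\EE Z^2=J$, and $Z=J$ when all $g_v$ equal $1$. So $\EE\prod g_v\leq1/J$. Form a random ideal by including each $v$ independently with probability $1-m_v$. Its norm is at most $Q$ with probability $J\prod m_v$, and this is at least $1/2$ by Markov's inequality.
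\end{proof}

Let $\Sigma$ be a finite set of places containing the archimedean ones. A \emph{box} in the ring $O_\Sigma$ of $\Sigma$-integers is given by conditions $|x-a_v|_v\leq|\lambda_v|_v$ for $v\in\Sigma$. Its \emph{size} is $Y=\prod|\lambda_v|_v$. In the next lemma all constants depend only on $k$.

\begin{lem}\label{box}
\begin{enumerate}
\item There is $c>0$ with the following property. For every box of size $Y\geq1/c$ there is a random element of $O_\Sigma$ which takes each value in the box with probability $\asymp1/Y$, and which is exactly uniformly distributed modulo every ideal of norm at most $cY$.
\item Let $x$ be this random element. Let $\psi_v\colon O_v/v\to[-5,5]$ have mean at most $9/q_v$ in absolute value, where $v$ runs over a set of primes of $O_\Sigma$ of norm at most $Y^{1/100}$. Then $\EE\exp(2\sum_v\psi_v(x)/q_v)\ll1$.
\item Let $\chi$ be a non-trivial quadratic Hecke character whose conductor has norm at most $Q$, with $Q\geq3$. Then for all $z\geq Q$,
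$$\sum_{Q<q_v\leq z}\frac{\chi(v)}{q_v}\leq O(1),\qquad\log L(1,\chi)\leq\sum_{q_v\leq Q}\frac{\chi(v)}{q_v}+O(1).$$
\end{enumerate}
\end{lem}
\begin{proof}
(1) For archimedean $v$, fix a Schwartz function $\phi_v\geq0$ which is at least $1$ on the unit ball and has compactly supported Fourier transform. For finite $v$, let $\phi_v$ be the indicator function of $O_v$. Give $x$ the weight $\prod_{v\in\Sigma}\phi_v((x-a_v)/\lambda_v)$, and apply Poisson summation to a residue class modulo $\fq$. If $\Nm\fq\leq cY$, the product formula excludes all non-zero frequencies. So the class has weight $c'Y/\Nm\fq$ for a constant $c'$.

(2) For large $Y$, apply Lemma \ref{sieve} with $Q^2=cY$ and $g_v=\exp(2(\psi_v-5)/q_v)$, noting that $1-m_v\leq20/q_v$. Then use $\EE\exp(2\psi_v/q_v)=1+O(q_v^{-2})$.

(3) The Hadamard factorization gives $(L'/L)(\sigma,\chi)\geq-O(\log Q)$ for $1<\sigma\leq2$, since the zeros contribute positively \cite[Chapter 5]{IK}. Hence $\log L(\sigma,\chi)\leq\log L(1+1/\log Q,\chi)+O(1)$ for $1\leq\sigma\leq1+1/\log Q$. By Mertens' estimates, $\log L(1+1/\log z,\chi)=\sum_{q_v\leq z}\chi(v)/q_v+O(1)$ for $z\geq3$. Both claims follow.
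\end{proof}

By enlarging the box, (1) also shows that a residue class modulo any $\fq$ contains $O(1+Y/\Nm\fq)$ of its points.

Now assume that $\Sigma$ contains the places above $2$ and that $O_\Sigma$ is principal. Fix $v_1\in\Sigma$ and a constant $c_0\geq2$. Let $W$ be a non-empty finite set of places outside $\Sigma$ with $\sum_{w\in W}1/q_w\leq1$. We call the primes outside $\Sigma\cup W$ \emph{ordinary}. Let $\mathfrak B_X\subset O_{\Sigma\cup W}$ be the box
$$|x|_{v_1}\leq c_0X,\quad|x|_v\leq c_0\ \ (v\in\Sigma\setminus\{v_1\}),\quad x\equiv2-\varpi_w^4\bmod w^5\ \ (w\in W).$$
It has size $Y\asymp X\prod_Wq_w^{-5}$. Probabilities refer to its random element from Lemma \ref{box}.

For $x\in\mathfrak B_X$, let $\Sel(x)$ be the group of those $d\in k^\times/k^{\times2}$ such that
\begin{itemize}
\item $d$ is a square in $k_w$ for all $w\in W$;
\item $v(d)$ is even for all ordinary $v\nmid x^2-4$;
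\item the Hilbert symbol $(d,x^2-4)_v$ is trivial for all ordinary $v$.
\end{itemize}
This group contains $2+x$ and $2-x$, because their sum is a square and both are squares at each $w\in W$. We call $x\in\mathfrak B_X$ \emph{$y$-exceptional} if $v(x^2-4)\leq1$ for all ordinary $v$ with $q_v\leq y$, and if either $v(x^2-4)\geq2$ for some ordinary $v$, or $|\Sel(x)|>4$.

\begin{prop}\label{selmer}
For every $\varepsilon>0$ there are $y$ and $m_0$, depending only on $\varepsilon,k,\Sigma,c_0$, such that the following holds. If $|W|\geq m_0$ and $X$ is sufficiently large, then $x$ is $y$-exceptional with probability at most $\varepsilon$.
\end{prop}
\begin{proof}
Implied constants depend only on $k,\Sigma,c_0$, while terms $o(1)$, for $X\to\infty$, may depend on all parameters. For $x\in\mathfrak B_X$, the ideals $(x\pm2)$ of $O_\Sigma$ have norm $O(X)$. By the unit theorem, an element of $O_\Sigma$ of norm at most $Z$ can be moved by the square of a unit into a fixed box of size $O(Z)$.

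\emph{Step 1: square factors.} The probability that $x\in\mathfrak B_X$ and $v^2\mid x\pm2$ for some ordinary $v$ with $q_v>y$ is
$$\ll\sum_{y<q_v\ll\sqrt X}(q_v^{-2}+Y^{-1})\ll1/y+o(1).$$

\emph{Step 2: divisors of middle size.} Let $\eta>0$ be small. We bound the probability that $x+2$ is divisible by a product of distinct ordinary primes with norm in $(X^{1/2-\eta},X^{1/2+\eta}]$. Let $R$ be the set of ordinary primes with $X^\eta<q_v\leq X^{1/200}$. Put $L=\sum_R1/q_v=\log(1/(200\eta))+o(1)$, and let $\omega_R$ count prime factors in $R$. By the inequalities of Chebyshev and Markov, outside an event of probability $O(1/L)$ we have
$$\omega_R(x+2)\leq1.1L,\qquad\sum_{v\mid x+2,\ q_v\leq X^\eta}\log q_v\leq L\eta\log X,$$
where $v$ is ordinary. Then $x+2$ has a squarefree divisor $\fd$ without prime factors of norm at most $X^\eta$, and with $X^{1/2-(L+1)\eta}<\Nm\fd\leq X^{1/2+\eta}$.

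Condition on $\fd\mid x+2$, and apply Lemma \ref{sieve} with $Q=X^{1/100}$ and weight $1/2$ for each further prime of $R$ dividing $x+2$. The remaining probability is at most
$$2^{1.1L}\sum_\fd\EE\big[1_{\fd\mid x+2}\,2^{-\omega_R(x+2)}\big]\ll2^{1.1L}e^{-L/2}\sum_\fd\frac{2^{-\omega_R(\fd)}}{\Nm\fd}.$$
The last sum extends over $O(L\eta\log X)$ dyadic ranges. Apply Lemma \ref{sieve} again, with the same $Q$, to generators of the ideals $\fd$. Each range contributes $O(e^{-L/2}/(\eta\log X))$. In total we obtain $O(1/L+L\,2^{1.1L}e^{-L})$, which tends to $0$ with $\eta$.

\emph{Step 3: small primes.} Let $0<\zeta\leq\eta/50$ and $z=X^\zeta$. By Markov's inequality, outside an event of probability $O(\zeta/\eta)+o(1)$ we have
\begin{equation}\label{smooth}
\sum_{v\text{ ordinary},\ v\mid x^2-4,\ q_v\leq z}\log q_v\leq\frac{\eta}{20}\log X .
\end{equation}

\emph{Step 4: the first moment.} Let $x$ be exceptional and outside the events above. Choose $d\in\Sel(x)$ outside $\langle2+x,2-x\rangle$ and represent it by a squarefree element of $O_\Sigma$. Then $(d)=\fd_1\fd_2$, where $\fd_1\mid x+2$ and $\fd_2\mid x-2$ are products of ordinary primes. Multiplying $d$ by $2+x$ or $2-x$ replaces $\fd_1$ or $\fd_2$ by the complementary divisor. So we may assume that $\Nm\fd_i\ll X^{1/2}$ for both $i$. Step 2 now gives $\Nm d\ll X^{1-\eta}$.

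Fix $d,\fd_1,\fd_2$, and let $\chi_d$ be the non-trivial quadratic character of $d$. Then $x$ lies in one residue class modulo $d$. Within this class it satisfies the following conditions at the ordinary primes with $q_v\leq z$.
\begin{itemize}
\item If $v\mid d$, then $v(x^2-4)=1$ and $(d,x^2-4)_v=1$. This depends on $x$ modulo $v^2$ and has conditional probability $(q_v-1)/(2q_v)$.
\item If $\chi_d(v)=-1$, then $v\nmid x^2-4$. This has probability $1-2/q_v$.
\end{itemize}
Lemma \ref{sieve} applies with $Q=X^{\eta/5}$, by \eqref{smooth} and because $Q^4\Nm d=o(Y)$. The factors $1/2$ at the small primes dividing $d$ compensate for the number of factorizations $\fd_1\fd_2$, up to a factor $2^{1/\zeta}$ from the large primes. Put $\psi_v(d)=\chi_d(v)$ for $v\nmid d$, and $\psi_v(d)=1$ for $v\mid d$. The probability under consideration is then
$$\ll\frac{2^{1/\zeta}}{\log z}\sum_d\frac{\Phi(d)}{\Nm d},\qquad\Phi(d)=\exp\sum_{v\text{ ordinary},\ q_v\leq z}\frac{\psi_v(d)}{q_v}.$$
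Here $d$ runs, modulo squares of units, over the squarefree non-squares of norm at most $X$ which are non-zero squares modulo every $w\in W$.

Consider the range $Z/2<\Nm d\leq Z$. The conductor of $\chi_d$ has norm $O(Z)$. By Lemma \ref{box}(3), discarding the primes with $q_v>Z^{1/100}$ from $\Phi(d)$ costs only a bounded factor. By Lemma \ref{box}(2), the truncated function has bounded second moment on a box of size $\asymp Z$ which contains these $d$. If $Z$ is large in terms of $W$, the conditions at $W$ hold with probability at most $2^{-|W|}$. By Cauchy--Schwarz, the range then contributes $O(2^{-|W|/2})$ to the sum. Each of the finitely many smaller ranges contributes $O(1)$. Step 4 therefore yields
$$O\big(2^{1/\zeta}\zeta^{-1}2^{-|W|/2}\big)+o(1).$$
It remains to choose $y$, $\eta$, $\zeta$ and $m_0$, in this order.
\end{proof}

\subsection{The case of quaternion algebras}

The passage to higher degree will require the following theorem over arbitrary number fields.

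\begin{thm}\label{quat}
Let $G=SL_1(D)$ for a quaternion algebra $D$ over $k$, and let $S$ be admissible. Then $C$ is central.
\end{thm}
\begin{proof}
By \cite{serre} we may assume that $D$ is a division algebra. Suppose that $C$ is not central, and take $\kappa,\fn,\mathcal P$ from Proposition \ref{generic}. We replace $\fn$ by a multiple, so that $\Sigma=S\cup\{v\mid\fn\}$ contains the places above $2$ and the ramified places of $D$, and so that $O_\Sigma$ is principal. We shrink $\mathcal P$ so that it misses $\Sigma$ and $\sum_{\mathcal P}1/q_w\leq1$.

Let $v_1,v_2\in S$ be two places splitting $D$. Let $B_X\subset SL_2(k_{v_1})$ be the set of matrices with entries of absolute value at most $X$. Its volume is $\asymp X^2$. For the other $v\in\Sigma$, choose non-empty, relatively compact open sets $\Omega_v\subset G(k_v)$ whose closures avoid the traces $\pm2$, subject to two conditions.
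\begin{itemize}
\item The algebra $k_{v_2}[t]$ is split for $t\in\Omega_{v_2}$.
\item For $v\mid\fn$, the set $\Omega_v$ is compact and contained in $K_v(\fn)$, and $\mathcal M_v\cap k_v[t]$ is the maximal order of $k_v[t]$ for all $t\in\Omega_v$.
\end{itemize}
At a split place, a small neighborhood of a regular diagonal element will do. At a ramified place, maximality is automatic. Choose $c_0$ so that these conditions imply the bounds on the trace in the definition of $\mathfrak B_X$.

Let $\varepsilon>0$, take $y$ and a finite set $W\subset\mathcal P$ as in Proposition \ref{selmer}, and let $\mathcal E$ be given by Proposition \ref{generic}. Implied constants below are independent of $\varepsilon,y,W,X$. For $w\in W$ put
$$\Omega_w=\{t\in K_w(w^2)\mid\tr t\equiv2-\varpi_w^4\bmod w^5\}.$$
Its elements are the $t=\frac12\tr t+\varpi_w^2t_0\in K_w(w^2)$, where $t_0$ is integral of trace zero and $\det t_0\equiv1$ modulo $w$. Thus $O_w[t_0]$ is the maximal order of $k_w[t]$. The determinant is a submersion at $t_0$ modulo $w$, so the trace is uniformly distributed in its class modulo $w^5$. Let $\nu$ be the product of the measures of the sets $\Omega_w$ in $K_w$.

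Let $\mathcal T$ be the set of $t\in\Gamma\cap\mathcal E$ which lie in $B_X$ at $v_1$, lie in $\Omega_v$ at the other places of $\Sigma\cup W$, and satisfy $v((\tr t)^2-4)\leq1$ at all ordinary $v$ with $q_v\leq y$.

\emph{An upper bound for each trace.} Let $r(x)$ be the number of $t\in\mathcal T$ with trace $x$. Suppose $r(x)\neq0$. Then $x\in\mathfrak B_X$, and the quadratic character $\chi_x$ of $x^2-4$ is non-trivial. Let $f=\prod f_v$, where $f_v$ is the indicator function
\begin{itemize}
\item of $B_{c_1X}$ at $v_1$, for a large constant $c_1$;
\item of a fixed compact neighborhood of $\overline{\Omega_v}$, avoiding the traces $\pm2$, at the other $v\in\Sigma$;
\item of $\Omega_w$ at $w\in W$, and of $K_v$ at ordinary $v$.
\end{itemize}
Put $G'=PGL_1(D)$ and let $\A_k$ be the full ring of adeles. Since $\Omega_w$ is invariant under $PGL_2(O_w)$, we have $f(h^{-1}th)=1$ for all $t\in\mathcal T$ and all $h$ in a neighborhood of $1$ in $G'(\A_k)$ independent of $W$ and $X$. The elements of $G(k)$ with trace $x$ form one $G'(k)$-orbit. The stabilizer is a one-dimensional torus with character $\chi_x$ and Tamagawa number $2$. Unfolding gives Siegel's formula \cite{weil}, and hence
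\begin{align*}
r(x)&\ll\int_{G'(k)\backslash G'(\A_k)}\sum_{t\in G(k),\ \tr t=x}f(h^{-1}th)\,dh\\
&=c_k\,L(1,\chi_x)\prod_{v\mid\infty}\delta_v(x)\prod_{v\nmid\infty}\Big(1-\frac{\chi_x(v)}{q_v}\Big)\delta_v(x).
\end{align*}
Here $\delta_v$ is the density of the image of $f_v\,dt$ under the trace, and $dt$ comes from a fixed invariant form on $G$.

At a split place write $t=x/2+\left(\begin{smallmatrix}s&\beta\\\gamma&-s\end{smallmatrix}\right)$. Then $\delta_v(x)$ is the density of $s^2+\beta\gamma$ at $x^2/4-1$, up to constant factors at finitely many places. For ordinary $v$, this density equals
$$(1-q_v^{-1})\int_{O_v}\big(1+v(x^2/4-1-s^2)\big)\,ds.$$
This is $1+\chi_x(v)/q_v$ if $v\nmid x^2-4$. It is always at most $1+3/q_v$, because the solutions of $s^2\equiv a$ modulo $v^i$ have measure at most $2q_v^{-\lceil i/2\rceil}$. At $v_1$, the density of $\beta\gamma$ on the unit box has only a logarithmic singularity. So $s^2+\beta\gamma$ has bounded density there, and scaling gives $\delta_{v_1}(x)\ll X$. At the other places of $\Sigma$ we have $\delta_v(x)\ll1$. Finally, $\prod_W\delta_w(x)\ll\nu\prod_Wq_w^5$.

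For ordinary $v$, let $\psi_v(x)=\chi_x(v)$ if $v\nmid x^2-4$, and $\psi_v(x)=5$ otherwise. The mean of $\psi_v$ is $9/q_v$. For large $X$, the conductor of $\chi_x$ has norm at most $X^3$, and $Y\geq X^{1/2}$. Lemma \ref{box}(3) now gives
\begin{equation}\label{upper}
r(x)\ll\frac{\nu X^2}{Y}\exp\sum_{v\text{ ordinary},\ q_v\leq Y^{1/100}}\frac{\psi_v(x)}{q_v}.
\end{equation}

\emph{A lower bound for $|\mathcal T|$.} By the bound on $\delta_v$, the condition at an ordinary prime with $q_v\leq y$ holds on a subset of $K_v$ of positive measure $1-O(q_v^{-2})$. So by Proposition \ref{generic}(1), the conditions outside $S$ define an open and closed subset of $\hGa$ of measure $\gg\nu$. It is a union of cosets of the closure of some normal subgroup $\Lambda\subset\Gamma$ of finite index.

Fix $a\in\prod_{v\in S\setminus\{v_1\}}\Omega_v$ and a small neighborhood $\mathcal O$ of $1$ in $G_S$. Integrate the sum in Lemma \ref{mixing} over $h=(h_1,a)$ with $h_1\in B_{X/c_2}$, for a large constant $c_2$. Only elements $t$ satisfying our conditions at $S$ contribute, and each contributes $O(1)$. So for large $X$, every coset of $\Lambda$ in $\Gamma$ contains $\gg X^2/[\Gamma:\Lambda]$ such elements. Therefore $|\mathcal T|\gg\nu X^2$.

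By \eqref{upper}, Lemma \ref{box}(2) and Cauchy--Schwarz, only $O(\sqrt\varepsilon\,\nu X^2)$ elements of $\mathcal T$ have $y$-exceptional trace. Only $o(X^2)$ have trace bounded by a given constant at $v_1$. Hence, if $\varepsilon$ is small, some $t\in\mathcal T$ has a trace $x$ which is not exceptional and for which $x^2-4$ is a square in $k_{v_1}$.

\emph{The descent.} The field $L=k(t)$ splits at $v_1$ and $v_2$. The order $\mathcal M\cap L$ is maximal at every $v\notin S$; for ordinary $v$ this follows from $v(x^2-4)\leq1$. So $U=\Gamma\cap L$ is the group of all $S$-units of $L$ of norm one. By Dirichlet's theorem it has rank at least $2$. It also contains $-1$, so $|U/U^2|\geq8$.

Using Hilbert's Theorem 90, define $d\colon U\to k^\times/k^{\times2}$ by $d(\alpha/\bar\alpha)=\alpha\bar\alpha$. This is a homomorphism with kernel $U^2$. We have $d(-1)=4-x^2$, and $d(b)=2+\tr b$ for $b\neq-1$.

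We claim that $d(U)\subset\Sel(x)$. The Hilbert symbols are trivial because $d(b)$ is a norm from $L$. At an ordinary $v\nmid x^2-4$, one of $2\pm\tr b$ is a unit, and $d(b)=d(-1)d(-b)$, so the valuation is even. Finally let $w\in W$. Since $t\in\mathcal E$, every $b\in U$ is congruent to $\pm1$ modulo $w$. Hence one of $d(b)$ and $d(-b)$ is a square in $k_w$, and so is $d(-1)$. This proves the claim. Thus $|\Sel(x)|\geq8$, although $x$ is not exceptional. This contradiction finishes the proof.
\end{proof}

\subsection{The case of higher degree}

We now come to the main result.

\begin{thm}\label{main}
Let $G$ be an absolutely almost simple, simply connected group of type $A$ over a number field $k$, and let $S$ be admissible. Assume that
\begin{enumerate}
\item[(a)] $G$ is not $SL_1(D)$ or $SU_1(D,\tau)$ for a division algebra $D$ of odd degree;
\item[(b)] if $G_S$ has only one non-compact factor, then this factor is not $SL_3(\Delta)$ for a central division algebra $\Delta$ over the local field.
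\end{enumerate}
Then the congruence kernel is central and finite, and it is dual to the metaplectic kernel. If $S$ contains a finite place, or a real place $v$ with $G(k_v)$ not simply connected, then every subgroup of finite index in $\Gamma$ is a congruence subgroup.
\end{thm}

Write $G=SU(B,\tau)$, where $B$ is central simple of degree $n$ over a quadratic \'etale $k$-algebra $k'$, and $\tau$ is a unitary involution \cite{KMRT}. Inner forms correspond to $k'=k\times k$. By Theorem \ref{quat} we may assume $n\geq3$. Eigenvalues refer to the standard $n$-dimensional representation over an algebraic closure.

If $n$ is odd, then $B$ is an algebra of $r\times r$ matrices with $r\geq3$ odd, by (a). Using an orthogonal basis, we let $z$ be the diagonal matrix with $(r-1)/2$ entries $1$ and $(r+1)/2$ entries $-1$. We put $m=n(r-1)/(2r)$. If $n$ is even, we put $m=n/2$ and take $z$ from the following lemma.

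\begin{lem}\label{exist}
If $n$ is even, there is $z\in B$ with $\tau(z)=z$, $z^2\in k^\times$ and reduced trace zero.
\end{lem}
\begin{proof}
For $a\in k^\times$, the solutions with $z^2=a$ form a homogeneous space of $G$. Its geometric stabilizer $S(GL_m\times GL_m)$ is connected, with one-dimensional maximal torus quotient. Such spaces satisfy the Hasse principle \cite[\S7]{borovoi}.

If $G$ is quasi-split at $v$, then $\left(\begin{smallmatrix}0&aI\\I&0\end{smallmatrix}\right)$ is a local solution for every $a$, because it is self-adjoint for the hyperbolic form. At each of the finitely many other places, some square class of $a$ is soluble. Indeed, if $v$ splits in $k'$, we use a quadratic subfield of a central simple $k_v$-algebra of even degree. If $v$ does not split, then $B$ is split over $k'_v$, and we take $\diag(I,-I)$ in an orthogonal basis. Now choose $a$ in these square classes.
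\end{proof}

In both cases, conjugation by $z$ is a $k$-automorphism $\theta$ of $G$ of order two. The eigenvalues of $z$ have multiplicities $m$ and $n-m$. The automorphism $\theta$ extends to $\hG$ and preserves $C$. For $t\in\hG$ we write $p(t)=t\theta(t)^{-1}$, so that $\theta(p(t))=p(t)^{-1}$.

\begin{lem}\label{cochar}
Let $G$ be isotropic at $v$. There is a $k_v$-cocharacter $\lambda_v$ of $G$ with $\theta\circ\lambda_v=\lambda_v^{-1}$ which has $r_v\geq1$ distinct positive weights. If $\rk_{k_v}G\geq2$ and $G(k_v)$ is not of the form $SL_3(\Delta)$, we can arrange $r_v\geq2$.
\end{lem}
\begin{proof}
Let $n$ be even. Over an algebraic closure, $z$ is antidiagonal in some basis. So $\theta$ takes some Borel subgroup to an opposite one. The type of a minimal $k_v$-parabolic is self-opposite, and the $k_v$-points of the corresponding flag variety are Zariski dense. Hence there is a minimal $k_v$-parabolic $P$ which is opposite to $\theta(P)$. Take a central $k_v$-cocharacter $\lambda_0$ of $P\cap\theta(P)$ which defines $P$. Then $\lambda_v=\lambda_0-\theta\lambda_0$ also defines $P$, and its weights are symmetric about $0$. It has $\lfloor\rho/2\rfloor$ positive weights if $G(k_v)=SL_\rho(\Delta)$, and $\rk_{k_v}G$ of them if $G(k_v)$ is unitary.

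Let $n$ be odd. If $G(k_v)=SL_\rho(\Delta)$, then $r\mid\rho$, and the eigenspaces of $z$ provide $\rho(r-1)/(2r)$ independent planes on which $z=\diag(1,-1)$. This number is at least $2$ unless $\rho=3$.

If $G(k_v)$ is unitary, the hermitian space is the orthogonal sum of the eigenspaces $V_\pm$ of $z$, with $m=\dim V_+<\dim V_-$. We can find $\min(m,\rk_{k_v}G)$ mutually orthogonal hyperbolic planes, each spanned by a vector of $V_+$ and a vector of $V_-$. At a real place this follows by counting signs. At a finite place it holds because a hermitian space represents every space of smaller dimension. Note that $m\geq2$ if $n\geq5$.

In each of these planes $z$ interchanges two lines, which are isotropic in the unitary case. Let $\lambda_v$ act on them with opposite non-zero weights, using different weights for different planes.
\end{proof}

Put $r_v=0$ at anisotropic places. Admissibility and (b) give $\sum_{v\in S}r_v\geq2$.

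\begin{lem}\label{choose}
Every non-empty open subset of $\hG$ contains some $t\in G(k)$ such that, for each $v\in S$, the eigenvalues of $p(t)$ have at least $r_v$ distinct $v$-adic absolute values greater than $1$.
\end{lem}
\begin{proof}
The open set contains a coset $\gamma\Lambda$ as in Lemma \ref{mixing}. Let $a\in G_S$ have the components $\lambda_v(s_v)$, with $|s_v|_v>1$, at the isotropic places, and $1$ elsewhere. For large $j$ there is $t\in\gamma\Lambda\cap\mathcal Oa^j\mathcal O^{-1}$. Then $p(t)=o_1a^jo_2a^jo_3$, where the $o_i$ are close to $1$ if $\mathcal O$ is small.

Order the eigenvalues of $a_v$ by decreasing absolute value, and suppose that there is a gap after the $i$-th one. Suitably rescaled, the operators $\bigwedge^ia_v^j$ converge to an idempotent of rank one. So a multiple of $\bigwedge^ip(t)$ is close to this idempotent and has a simple dominant eigenvalue. Thus $p(t)$ has a gap in the same position. The eigenvalues of $p(t)$ are stable under inversion, and the lemma follows.
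\end{proof}

\begin{prop}\label{classes}
Let $w\notin S$ be a place where $G$ is isotropic, and let $c\in C$. Then $G(k_w)$ fixes the conjugacy class of $p(c)$ in $C$.
\end{prop}
\begin{proof}
Let $e\geq1$ be a multiple of the number of roots of unity in every extension of $k$ of degree $m$. Put
$$\mathfrak p=\{y\in B\otimes k_w\mid\tau(y)=-y,\ zy=-yz\}.$$
For $y\in\mathfrak p$ with $1\pm y$ invertible, the element $\Cay(y)=(1+y)(1-y)^{-1}$ lies in $G(k_w)$ and is inverted by $\theta$. We first show that $\Cay(y)^e$ has a lift to $\hG$ which commutes with $p(c)$.

Choose an auxiliary place $w'\notin S\cup\{w\}$ at which $G$ is split and $z^2$ is a square. Let $\mathcal U$ be a small open neighborhood of $c$ in $\hG$. Its image under $\pi$ is a neighborhood of $1$. We impose two open conditions on $t\in\mathcal U$, writing $p=p(t)$.
\begin{enumerate}
\item At $w$: for a fixed small $s\in k_w^\times$, the element $t$ is so close to $\Cay(sy)$ that $y_t=(p-p^{-1})/(8s)$ is close to $y$.
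\item At $w'$: the eigenvalue $1$ of $p$ has multiplicity $n-2m$. The other eigenvalues $\mu_i^{\pm1}$, $1\leq i\leq m$, are distinct, and the $\mu_i+\mu_i^{-1}$ are conjugate over $k_{w'}$.
\end{enumerate}
Condition (2) is open, because $p$ always fixes a subspace of dimension $n-2m$ and its eigenvalues are stable under inversion. It can be met arbitrarily close to $1$. Indeed, in a basis of eigenvectors of $z$, take $t=\Cay(s'y')$ with $s'$ small and $y'=\left(\begin{smallmatrix}0&\xi\\I&0\end{smallmatrix}\right)\oplus0$, where the invertible matrix $\xi$ generates a field of degree $m$. So the two conditions define a non-empty open subset of $\mathcal U$. Choose $t\in G(k)$ in it by Lemma \ref{choose}.

By (2), the algebra $k[p+p^{-1}]$ has a factor $E$ which is a field of degree $m$ and carries the eigenvalues $\mu_i+\mu_i^{-1}$. The centralizer of $E$ in the corresponding corner of $B$ is a $\tau$-stable quaternion algebra over $E\otimes k'$. Its special unitary group $H$ is simply connected of type $A_1$ over $E$, so $H=SL_1(D')$ for a quaternion algebra $D'$ over $E$. The restriction of scalars of $H$ is a subgroup of $G$. We have $p\in H(E)$, and $b_t=\Cay(y_t)$ is an element of $H(E\otimes k_w)$ which commutes with $p$.

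Let $S'$ be the set of places of $E$ above $S$ which are archimedean or split $D'$. Distinct absolute values greater than $1$ among the eigenvalues of $p$ belong to distinct places of $E$, and $H$ is non-compact at each of these. Hence $H$ has $S'$-rank at least $\sum_{v\in S}r_v\geq2$, and $S'$ is admissible. By Theorems \ref{quat} and \ref{known}, the congruence kernel of $(H,S')$ is central, of order dividing $e$. So if $\hat b_t\in\widehat H$ lifts $b_t$, then $[\hat b_t,p]$ lies in this kernel, and $\hat b_t^{\,e}$ commutes with $p$.

The group $H(E)\cap\Gamma$ is $S'$-arithmetic, because $H$ is compact at the omitted places above $S$. Therefore the inclusion $H(E)\to G(k)$ extends to a continuous homomorphism $\widehat H\to\hG$. We obtain a lift of $b_t^e\in G(k_w)$ to $\hG$ which commutes with $p(t)$. Now let $\mathcal U$ shrink to $c$ and let $y_t\to y$. Since $C$ is compact, a subsequence of these lifts converges. The limit lifts $\Cay(y)^e$ and commutes with $p(c)$.

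The stabilizer in $G(k_w)$ of the class of $p(c)$ is thus a closed subgroup containing all the elements $\Cay(y)^e$. Its Lie algebra contains $\mathfrak p$. It therefore contains the non-zero ideal $\mathfrak p+[\mathfrak p,\mathfrak p]$, so the stabilizer is open. It is not compact, since the element $\lambda_w(\varpi_w)$ from Lemma \ref{cochar} is of the form $\Cay(y)$. Hence it is all of $G(k_w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{known}(1), it suffices to verify the hypothesis of Lemma \ref{reduction}. Let $N\subset C$ be open and normal in $\hGa$, and let $N_\infty$ be the intersection of its $\hG$-conjugates. For $c\in N\cap\theta(N)$ we have $p(c)\in N$. The group $G(\A)$ is the product of $K$ and the closed subgroup generated by the isotropic factors $G(k_w)$. So Proposition \ref{classes} gives $p(c)\in N_\infty$. As $\theta(p(c))=p(c)^{-1}$, we also have $p(c)\in\theta(N_\infty)$.

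The group $\hG\rtimes\langle\theta\rangle$ acts on $\bar C=C/(N_\infty\cap\theta(N_\infty))$, and we have just shown that $\theta$ fixes an open subgroup of $\bar C$ pointwise. The elements with this property form a normal subgroup. This subgroup contains $p(\gamma)$ for every $\gamma\in\Gamma\cap\theta(\Gamma)$, and some of these elements of $\Gamma$ are non-central, by Zariski density. So it meets $\Gamma$ in a subgroup $\Lambda$ of finite index. Since $\Lambda$ is finitely generated, it fixes pointwise a single open normal subgroup $\bar C_0$ of $\bar C$. So does its closure $\widehat\Lambda$, which is open in $\hG$.

Let $N'$ be the image in $\bar C$ of any $\hG$-conjugate of $N$. All $\widehat\Lambda$-conjugates of $N'$ contain the normal subgroup $N'\cap\bar C_0$, whose index is at most $[C:N][\bar C:\bar C_0]$. Their number is therefore bounded by a constant $j$ independent of $N'$.

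For almost all $w$, the group $K_w$ lies in $\pi(\widehat\Lambda)$ and is topologically generated by its pro-$\ell$ subgroups, where the residue characteristic $\ell$ exceeds $j$. Such a group has no proper open subgroup of index at most $j$. So $K_w$ fixes every conjugate of $N$. In other words, $N$ is fixed by all $G(k_w)$-conjugates of $K_w$, and these generate $G(k_w)$.
\end{proof}

\section{Characters and free actions}\label{appl}

\subsection{The list of characters}

We return to the problem from the introduction.

\begin{thm}
Let $G$ and $S$ be as in Theorem \ref{main}. Assume that $G$ has rank at least two at some place of $S$ and is non-compact at every archimedean place. Assume also that $S$ contains a finite place, or a real place $v$ with $G(k_v)$ not simply connected. Then every extremal character of $\Gamma$ is either
\begin{enumerate}
\item the normalized character of an irreducible representation of a congruence quotient of $\Gamma$, or
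\item a homomorphism from the center of $\Gamma$ to the circle, extended by zero.
\end{enumerate}
\end{thm}
\begin{proof}
The group $G_S$ has a non-compact factor with property (T). So an extremal character either vanishes off the center or comes from a finite-dimensional unitary representation; see \cite{BBH} and \cite[Theorem 1.3]{DGGHL}. In the first case its restriction to the center is multiplicative, since its GNS representation is a factor representation. In the second case the representation has finite image by Margulis' superrigidity theorem \cite[Chapter VIII]{margulis}, as there is no compact archimedean factor. Its kernel is a congruence subgroup by Theorem \ref{main}.
\end{proof}

For example, this describes the characters of the norm-one group of a maximal order in any division algebra of even degree $n\geq4$ over any number field, provided the algebra splits at some real place.

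\subsection{Actions on probability spaces}

For stabilizers, property (T) is not needed.

\begin{cor}
Let $G$ and $S$ be as in Theorem \ref{main}, with $S$ the set of archimedean places. Assume that $G(k_v)$ is not simply connected for some real $v$. Then every ergodic measure-preserving action of $\Gamma$ on a standard probability space either has central stabilizers almost everywhere, or is isomorphic to the action on the cosets of a congruence subgroup.
\end{cor}
\begin{proof}
The group $\Gamma$ embeds as an irreducible lattice in the product of the non-compact factors of $G_S$. By \cite[Theorem 1]{MY}, almost every stabilizer is central or has finite index. Now use ergodicity and Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} U.~Bader, R.~Boutonnet and C.~Houdayer, \emph{Charmenability of higher rank arithmetic groups}, Ann. H. Lebesgue 6 (2023).

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).

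\bibitem{bekka} B.~Bekka, \emph{Operator-algebraic superrigidity for $SL_n(\mathbb Z)$, $n\geq3$}, Invent. Math. 169 (2007).

\bibitem{borovoi} M.~Borovoi, \emph{Abelianization of the second nonabelian Galois cohomology}, Duke Math. J. 72 (1993).

\bibitem{DGGHL} A.~Dogon, M.~Glasner, Y.~Gorfine, L.~Hanany and A.~Levit, \emph{Non-uniform higher-rank lattices are character rigid}, arXiv:2507.21862.

\bibitem{erdos} P.~Erd\H{o}s, \emph{An asymptotic inequality in the theory of numbers}, Vestnik Leningrad. Univ. 15 (1960).

\bibitem{EM} A.~Eskin and C.~McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem{FK} \'E.~Fouvry and J.~Kl\"uners, \emph{On the 4-rank of class groups of quadratic number fields}, Invent. Math. 167 (2007).

\bibitem{HB} D.~R.~Heath-Brown, \emph{The size of Selmer groups for the congruent number problem}, Invent. Math. 111 (1993).

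\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{KMRT} M.-A.~Knus, A.~Merkurjev, M.~Rost and J.-P.~Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem{KPS} P.~Koymans, C.~Pagano and E.~Sofos, \emph{Elliptic fibrations and $3\cdot2^k$}, preprint, 2024.

\bibitem{MY} S.~Machado and Y.~Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem{margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{OAI} OpenAI, \emph{The Margulis--Platonov conjecture over number fields}, preprint, September 2026, github.com/openai/math.

\bibitem{PT} J.~Peterson and A.~Thom, \emph{Character rigidity for special linear groups}, J. Reine Angew. Math. 716 (2016).

\bibitem{PlR92} V.~P.~Platonov and A.~S.~Rapinchuk, \emph{Abstract properties of $S$-arithmetic groups and the congruence problem}, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).

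\bibitem{prasad} G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).

\bibitem{PR96} G.~Prasad and A.~S.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).

\bibitem{PRsurvey} G.~Prasad and A.~S.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

\bibitem{PR16} G.~Prasad and A.~S.~Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016), arXiv:1503.03713.

\bibitem{rap26} A.~S.~Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.

\bibitem{serre} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $SL_2$}, Ann. of Math. 92 (1970).

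\bibitem{weil} A.~Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
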